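# Dislocations and domain walls in a randomly pinned planar elastic medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider ground states of the two-dimensional solid-on-solid model on a disordered substrate, a standard lattice model for an array of non-intersecting lines pinned by impurities. Zeng, Leath and Fisher predicted that such a medium is unstable to dislocations, the best placed one in a box of side $L$ gaining an energy of order $(\log L)^{3/2}$. We prove this prediction, with constant $\sqrt2/(3\pi)$, and find the critical core energy. We also prove that domain walls are exactly loop-erased random walks. This accounts for the fractal dimension $5/4$ and the $\mathrm{SLE}_4$ left-passage formula observed by Schwarz, Karrenbauer, Schehr and Rieger.

## 1 Introduction

A dense array of non-intersecting lines in a planar random environment models flux lines in a superconducting film and steps on a crystal surface [Ka, CO, TD]. The lines are the level lines of a height function, and a dislocation is a point where a line ends. A phase which is pinned by the disorder but free of unbound dislocations is called a Bragg glass [GL]. Without disorder, a dislocation in a box of side $L$ costs an energy of order $\log L$. The question is whether disorder can repay this cost.

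Zeng, Leath and Fisher [ZLF] argued, from renormalization group predictions and simulations, that in two dimensions it can. They predicted that the energy of a dislocation at a fixed position has mean and standard deviation of order $\log L$, and that optimizing the position gives an energy of order $-(\log L)^{3/2}$. No fixed core energy can then keep dislocations out. See [Mi, LG] for related work, and [PR] for simulations of the model studied here.

A second question concerns the domain wall created by a unit step in the boundary heights. Schwarz, Karrenbauer, Schehr and Rieger [SKSR] measured its fractal dimension to be $1.25\pm0.01$, the value for $\mathrm{SLE}_2$. They also found that it obeys Schramm's left-passage formula with $\kappa=4.00\pm0.01$. They concluded that it is not an SLE, and left it unidentified.

In this paper we answer both questions for the solid-on-solid model on a disordered substrate. To our knowledge these predictions had not been proved for any pinned elastic medium. The closest rigorous work on this model is that of Garban and Sepúlveda [GS], which concerns height fluctuations at high temperature and without dislocations.

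The exponent $3/2$ has a simple origin. Lengths between $\mathrm e^t$ and $\mathrm e^{t+dt}$ contribute variance $t\,dt/(8\pi^2)$ to the energy of a dislocation, and multiply the number of available positions by $\mathrm e^{2dt}$. Choosing the position from the coarsest scale downwards therefore gains
$$\int_0^{\log L}2\sqrt{t/(8\pi^2)}\,dt=\frac{\sqrt2}{3\pi}(\log L)^{3/2}.$$

Our strategy has a parallel in the work of Corwin and Nica [CN] on finitely many non-intersecting polymers in weak disorder. They express averages over the disorder through a determinantal ensemble without disorder, and control the resulting series through $L^2$ norms of its correlation functions. We take two analogous steps for lines at positive density, though we use none of their estimates. Here the determinantal ensemble is a uniform spanning tree, and the $L^2$ norms control exponential moments of the energy.

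The tree enters through a decomposition of a Voronoi cell which is known in tropical geometry [MZ, ABKS, dJS], and which we reprove in the form we need. The optimization over scales follows the treatment of branching random walks with varying variance [FZ] and Kistler's coarse graining [Ki].

### 1.1 Conventions

We write $\ell=\log L$. "With high probability" (whp) means with probability tending to one as $L\to\infty$. The constants $c,C$ are absolute unless a dependence is indicated. Terms $o(\cdot)$ are uniform over all lattice points, but may depend on the integer $K$ of Definition 3.4.

### 1.2 Main results

**Definition 1.1.** Let $\mathsf G$ be a finite connected plane graph with vertices $V$, edges $E$ and faces $V^*$. We identify $E$ with the edge set of the dual graph $\mathsf G^*$, and orient each dual edge $e$ from a face $e^-$ to a face $e^+$.

For $g:V^*\to\mathbb R$ put $dg(e)=g(e^+)-g(e^-)$, and let $\partial$ be the adjoint of $d$. For $f:V\to\mathbb R$ let $\nabla f(e)$ be the value of $f$ on the left of $e$ minus its value on the right. By planar duality, the flows $m\in\mathbb Z^E$ with $\partial m=0$ are exactly the gradients $\nabla\nu$ with $\nu\in\mathbb Z^V$.

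Let $(a_v)_{v\in V}$ be iid and uniform on $[0,1)$. The energy of $m\in\mathbb Z^E$ is
$$H(m)=\tfrac12\|m+\nabla a\|^2 .$$
For $m=\nabla\nu$ this is the energy $\frac12\sum_{v\sim w}(\phi_v-\phi_w)^2$ of the surface $\phi=\nu+a$. In general $\partial m(z)$ is the *dislocation charge* of the face $z$. Put
$$\mathcal H(q)=\min\{H(m):\partial m=q\},\qquad \mathcal E(y,z)=\mathcal H(\mathbf 1_z-\mathbf 1_y)-\mathcal H(0).$$
The *string* from $y$ to $z$ is the difference of the two minimizers in the definition of $\mathcal E(y,z)$.

**Definition 1.2.** The *free box* is the grid with vertices $\{\frac12,\dots,L-\frac12\}^2$. Its inner faces are identified with $\Lambda=\{1,\dots,L-1\}^2$, and its outer face is denoted by $o$. Thus $\mathcal E(o,z)$ is the energy of a single dislocation at $z$.

The *critical core energy* is
$$\mu_L=\sup_{q\ne0}\frac{\mathcal H(0)-\mathcal H(q)}{\sum_{z\in\Lambda}|q(z)|},$$
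where $q$ ranges over integer functions on $V^*$ with sum zero. The minimizer of $H(m)+\mu\sum_{z\in\Lambda}|\partial m(z)|$ has no dislocations if $\mu>\mu_L$, and has some if $\mu<\mu_L$.

**Theorem 1.3.** *Let $\gamma=\sqrt2/(3\pi)$. In the free box, as $L\to\infty$, we have in probability*
$$\frac{\min_{z\in\Lambda}\mathcal E(o,z)}{\ell^{3/2}}\to-\gamma,\qquad \frac{\min_{y,z\in\Lambda}\mathcal E(y,z)}{\ell^{3/2}}\to-2\gamma,\qquad \frac{\mu_L}{\ell^{3/2}}\to\gamma .$$
*Moreover, for each $\beta<1$, whp every pair $y,z\in\Lambda$ minimizing $\mathcal E(y,z)$ has $|y-z|>L^\beta$.*

So for large core energy $\mu$, dislocations first enter the ground state when $\log L\sim(\mu/\gamma)^{2/3}$, and the optimal pair is unbound. At a fixed position we have the following.

**Theorem 1.4.** *Let $z=z_L$ lie in $\Lambda\cap[L/4,3L/4]^2$. Then $4\pi\,\mathcal E(o,z)/\ell$ converges in distribution to a Gaussian with mean $1$ and variance $1$.*

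Our results on strings and walls are exact in finite volume.

**Theorem 1.5.** *Let $\mathsf G$ be as in Definition 1.1 and fix a face $y$. Almost surely the strings from $y$ to the other faces are unit flows along the branches of a spanning tree of $\mathsf G^*$, and this tree is uniformly distributed. In particular, the string from $y$ to $z$ has the law of the loop erasure of a simple random walk on $\mathsf G^*$ from $y$ to $z$.*

In the free box, the reversed string of a dislocation at the centre is therefore a loop-erased walk stopped on leaving $\Lambda$. Such a walk has expected length $L^{5/4+o(1)}$ [Ke, Ma, BM], and its scaling limit is radial $\mathrm{SLE}_2$ [LSW].

**Corollary 1.6.** *Consider heights $\phi_x\in\mathbb Z+a_x$ for $x\in\{1,\dots,L-1\}^2$. Let $\phi^0$ be the ground state with boundary heights $0$. Let $\phi^1$ be the ground state with boundary heights $1$ on an arc $I$ and $0$ elsewhere. Let $y,z$ be the plaquettes at the two ends of $I$.*

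*Then $\phi^1-\phi^0$ is the indicator of one side of a dual path. This path has the law of the loop-erased walk from $y$ to $z$ on the $L\times L$ grid of plaquettes with free boundary. Moreover, $\mathbb P(\phi^1_x-\phi^0_x=1)$ is the discrete harmonic measure of $I$ seen from $x$.*

**Remark 1.7.** Schramm's formula [Sc] at $\kappa=4$ is the harmonic measure of a boundary arc. The two observations of [SKSR] are thus consistent: the wall is a loop-erased walk, but one whose underlying walk is reflected at the boundary.

**Remark 1.8.** The proofs use zero temperature, the quadratic energy and the uniform law of $a$. We do not prove universality, and we do not determine the density of dislocations when $\mu<\mu_L$.

### 1.3 Outline

Section 2 gives the spanning tree representation and proves the main results, deferring Propositions 2.4, 2.5 and 2.6. Section 3 estimates the determinantal kernel and its $L^2$ norms. Section 4 turns these estimates into control of exponential moments and proves Proposition 2.4. Section 5 proves Propositions 2.5 and 2.6.

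## 2 Definitions and Proof of Main Results

### 2.1 The uniform spanning tree

**Definition 2.1.** Fix a face $o$ of $\mathsf G$. Let $G_z=G(z,\cdot)$ be the function on $V^*$ with $G_z(o)=0$ and $\partial dG_z=\mathbf 1_z-\mathbf 1_o$. Put $\bar G_z(e)=\frac12(G_z(e^+)+G_z(e^-))$.

Let $\mathcal C=\ker\partial$ and $\mathcal C_{\mathbb Z}=\mathcal C\cap\mathbb Z^E$. Let $Y$ be the orthogonal projection onto $\mathcal C^\perp=d\,\mathbb R^{V^*}$. Its entry $Y(e,e')$ is the mixed difference of $G$ across $e$ and $e'$.

For a uniform spanning tree $T$ of $\mathsf G^*$ and $F:E\to\mathbb R$, define
$$X(F)=\sum_e\big(\mathbf 1\{e\in T\}-Y(e,e)\big)F(e),\qquad \Psi(z)=X(\bar G_z).$$

We use three standard facts about $T$.

* It is determinantal with kernel $Y$: $\mathbb P(S\subset T)=\det[Y(e,e')]_{e,e'\in S}$ for $S\subset E$ [BP].
* It is negatively associated: increasing functions of disjoint sets of edges have non-positive covariance [Ly].
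* The path in $T$ between two vertices is a loop-erased random walk [Pe].

The first fact and $Y^2=Y$ give
$$\mathcal Q(F,F'):=\operatorname{Cov}(X(F),X(F'))=\tfrac12\sum_{e,e'}Y(e,e')^2\,(F(e)-F(e'))(F'(e)-F'(e')).\tag{2.1}$$
We write $\mathcal Q(F)=\mathcal Q(F,F)$.

### 2.2 The tree representation – proof of Theorem 1.5 and Corollary 1.6

For a spanning tree $T$ and $e\in T$, let $\tau_e=1$ if $e$ points away from $o$, and $\tau_e=-1$ otherwise. Let $B_T$ be the set of $u\in\mathbb R^E$ with $u_e=-\tau_e/2$ for $e\in T$ and $|u_e|<1/2$ for $e\notin T$.

**Proposition 2.2.** *Almost surely there is a unique minimizer $m^0$ of $H$ on $\mathcal C_{\mathbb Z}$, and a unique pair $(T,u)$ with $u\in B_T$ such that*
$$\eta:=m^0+\nabla a=(I-Y)u.$$
*The tree $T$ is uniform. Given $T$, the variables $u_e$, $e\notin T$, are iid and uniform on $(-\frac12,\frac12)$.*

*The strings from $o$ are the branches of $T$. Moreover, for all $z$ and $q$,*
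$$\mathcal E(o,z)=\psi(z):=-\langle u,dG_z\rangle,\qquad \mathcal H(q)-\mathcal H(0)\ge\langle\psi,q\rangle.\tag{2.2}$$

*Proof.* Modulo $\mathcal C_{\mathbb Z}$, the vector $\nabla a$ is uniform on the torus $\mathcal C/\mathcal C_{\mathbb Z}$. Hence $m^0$ is almost surely unique, and $\eta$ is uniform on the Voronoi cell
$$\mathrm{Vor}=\{\eta\in\mathcal C:\|\eta\|\le\|\eta+m\|\text{ for all }m\in\mathcal C_{\mathbb Z}\}.$$

Now take any $T$ and any $u\in B_T$, and define $\psi$ as in (2.2). Then $\psi(o)=0$ and $d\psi=-Yu$. So $\eta=(I-Y)u$ equals $u+d\psi$, and for $m\in\mathbb Z^E$,
$$\tfrac12\|\eta+m\|^2-\tfrac12\|\eta\|^2=\langle\psi,\partial m\rangle+\sum_e\big(u_em_e+\tfrac12m_e^2\big).\tag{2.3}$$
Each summand is non-negative. It vanishes exactly when $m_e=0$, or when $e\in T$ and $m_e=\tau_e$.

Taking $\partial m=0$ shows that $\eta\in\mathrm{Vor}$. A flow supported on $T$ is determined by $\partial m$. So among flows with $\partial m=\mathbf 1_z-\mathbf 1_o$, the unique minimizer of (2.3) is the unit flow along the branch from $o$ to $z$, and the minimum is $\psi(z)$. In particular $\eta$ determines $T$. The sets $P_T=(I-Y)B_T$ are therefore disjoint subsets of $\mathrm{Vor}$.

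It remains to compute volumes. Let $\Delta$ be the covolume of $\mathcal C_{\mathbb Z}$ in $\mathcal C$. The fundamental cycles $c_e$, $e\notin T$, form a basis of $\mathcal C_{\mathbb Z}$, and
$$\langle(I-Y)\mathbf 1_e,c_{e'}\rangle=\mathbf 1\{e=e'\}\qquad(e,e'\notin T).$$
So $I-Y$ maps $B_T$ bijectively onto a parallelepiped spanned by the dual basis, which has volume $1/\Delta$.

Another basis of $\mathcal C_{\mathbb Z}$ is given by $\nabla\mathbf 1_v$, with one vertex $v$ omitted. By the matrix-tree theorem, $\Delta^2$ is the number of spanning trees of $\mathsf G$, and hence of $\mathsf G^*$. The sets $P_T$ thus have total volume $\Delta=\mathrm{vol}(\mathrm{Vor})$, and they cover $\mathrm{Vor}$ up to a null set.

This gives the law of $(T,u)$. The remaining claims follow from (2.3). ∎

*Proof.* (Of Theorem 1.5) Apply Proposition 2.2 with $o=y$. ∎

*Proof.* (Of Corollary 1.6) Merge the boundary sites into one vertex. The dual graph is then the $L\times L$ grid of plaquettes. Setting $a=0$ at the merged vertex does not change the law of $\nabla a$ modulo $\mathcal C_{\mathbb Z}$.

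The gradients of surfaces with the boundary values of $\phi^1$ are exactly the vectors $m+\nabla a$ with $m\in\mathbb Z^E$ and $\partial m=\pm(\mathbf 1_z-\mathbf 1_y)$, the sign being fixed by the orientation of $I$. So $\nabla(\phi^1-\phi^0)$ is a string, and Theorem 1.5 gives the claims about the path.

Let $b$ be the discrete harmonic function with the boundary values of $\phi^1$. Its gradient is orthogonal to the gradient of every function vanishing on the boundary. Hence $\phi^1-b$ is the ground state with zero boundary heights and offsets $a-b$. These offsets are again iid uniform modulo $1$, so $\mathbb E(\phi^1-\phi^0)=b$. ∎

### 2.3 Energies as linear statistics – proof of Theorems 1.3 and 1.4

**Lemma 2.3.** *Almost surely $\mathcal E(y,z)\le\mathcal E(y,w)+\mathcal E(w,z)$ for all faces $y,w,z$. With $U_z=\sum_{e\notin T}u_e\,dG_z(e)$,*
$$\mathcal E(o,z)=\tfrac12G(z,z)-\Psi(z)-U_z.\tag{2.4}$$

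*Proof.* Give a step along $e$ in direction $s=\pm1$ the cost $\frac12+s\eta_e$. These costs do not depend on the choice of root. Apply Proposition 2.2 with root $y$. Since $\eta=u+d\psi$, a walk from $y$ to $z$ has total cost
$$\mathcal E(y,z)+\sum_{\text{steps}}\big(\tfrac12+su_e\big).$$
The sum is non-negative and vanishes for the branch of the tree. So $\mathcal E(y,z)$ is the least cost of a walk from $y$ to $z$, which gives the triangle inequality.

Return to the root $o$. If $w$ is the endpoint of $e\in T$ farther from $o$, then $\frac12\tau_e\,dG_z(e)=G_z(w)-\bar G_z(e)$. Each face $w\ne o$ arises from exactly one edge of $T$. So (2.2) gives
$$\mathcal E(o,z)=\sum_wG_z(w)-\sum_{e\in T}\bar G_z(e)-U_z.$$
This is (2.4) up to a deterministic constant.

To find the constant, fix an integer flow $m$ with $\partial m=\mathbf 1_z-\mathbf 1_o$. Then $Ym=dG_z$, and
$$\mathcal H(\partial m)=\tfrac12\|dG_z\|^2+\tfrac12\operatorname{dist}\big(\nabla a+(I-Y)m,\ \mathcal C_{\mathbb Z}\big)^2 .$$
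By translation invariance on the torus, the last term has the law of $\mathcal H(0)$. Hence $\mathbb E\,\mathcal E(o,z)=\frac12\|dG_z\|^2=\frac12G(z,z)$. ∎

From now on $\mathsf G$ is the free box and $o$ is its outer face. Then $G$ is the Dirichlet Green function of $\Lambda$, and $T$ is the wired uniform spanning tree. Let $\delta(x)$ be the distance from $x$ to the boundary of $[0,L]^2$. Put
$$\gamma_\beta=\frac{\sqrt2}{2\pi}\Big(\sqrt\beta-\tfrac13\beta^{3/2}\Big).$$
This is strictly increasing on $[0,1]$, and $\gamma_1=\gamma$. The next three propositions are proved in Sections 4 and 5.

**Proposition 2.4.** *If $\delta(z)\ge L/4$, then $4\pi\Psi(z)/\ell$ converges in distribution to a standard Gaussian.*

**Proposition 2.5.** *For $\epsilon>0$ and $\beta\in(0,1)$, whp*
$$\max_{z\in\Lambda}|\Psi(z)|\le(\gamma+\epsilon)\ell^{3/2},\qquad \max_{|y-z|\le L^\beta}|\Psi(y)-\Psi(z)|\le(2\gamma_\beta+\epsilon)\ell^{3/2}.$$

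**Proposition 2.6.** *For $\epsilon>0$, whp both $\max_z\Psi(z)$ and $\max_z(-\Psi(z))$ are at least $(\gamma-\epsilon)\ell^{3/2}$.*

*Proof.* (Of Theorem 1.3) By Lemma 3.2 below, $\|dG_z\|^2=G(z,z)\le C\ell$. Hoeffding's inequality, conditionally on $T$, then gives $\max_z|U_z|\le C\ell$ whp. So whp $\psi=-\Psi+O(\ell)$ uniformly on $\Lambda$. By Propositions 2.5 and 2.6, in probability,
$$\ell^{-3/2}\min_z\psi(z)\to-\gamma,\qquad\ell^{-3/2}\max_z|\psi(z)|\to\gamma .$$
The first of these is the first claim. By (2.2),
$$-\min_{z\in\Lambda}\psi(z)\le\mu_L\le\max_{z\in\Lambda}|\psi(z)|,$$
which gives the limit for $\mu_L$.

The map $(a,m)\mapsto(1-a,-m)$ preserves $H$. So $\min_y\mathcal E(y,o)$ has the same law as $\min_z\mathcal E(o,z)$. By (2.2) and Lemma 2.3,
$$\psi(z)-\psi(y)\le\mathcal E(y,z)\le\mathcal E(y,o)+\mathcal E(o,z).$$
These two inequalities give the limit $-2\gamma$. The left one and Proposition 2.5 also show that whp $\mathcal E(y,z)\ge-(2\gamma_\beta+2\epsilon)\ell^{3/2}$ whenever $|y-z|\le L^\beta$. Since $\gamma_\beta<\gamma$, no such pair is a minimizer. ∎

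*Proof.* (Of Theorem 1.4) Lemma 3.2 gives $\frac12G(z,z)=\ell/(4\pi)+O(1)$. Also $\mathbb EU_z^2\le C\ell$. Now apply (2.4) and Proposition 2.4. ∎

## 3 The Determinantal Kernel and its $L^2$ Norms

We regard dual edges as edges of $\mathbb Z^2$ and identify them with their midpoints.

**Definition 3.1.** Put $r_z(x)=\max(1,|x-z|)$. For $0\le s\le t$ let
$$F_z^{[s,t]}(e)=\frac1{2\pi}\min\big\{(t-\log r_z(e))_+,\ t-s\big\}.$$
Let $\mathcal D(F)$ be the sum of $(F(e)-F(e'))^2$ over pairs with $|e-e'|\le1$.

The functions $F_z^{[s,t]}$ add over adjacent intervals, and $\mathcal D(F_z^{[s,t]})\le C(1+t-s)$.

### 3.1 Kernel estimates

**Lemma 3.2.**

*i) $|Y(e,e')|\le C(1+|e-e'|)^{-2}$.*

*ii) Suppose $e,e'$ are parallel to the axes $i,j$, and $x=e-e'$ satisfies $0<|x|\le\delta(e)/4$. Then, with a sign depending only on the orientations,*
$$Y(e,e')=\pm\tfrac1{2\pi}\partial_i\partial_j\log|x|+O\big(|x|^{-3}+\delta(e)^{-2}\big).$$

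*iii) $G(z,z)=\frac1{2\pi}\log\delta(z)+O(1)$. The function $W_z=\bar G_z-F_z^{[0,\log\delta(z)]}$ satisfies $\|W_z\|_\infty+\mathcal D(W_z)\le C$.*

*Proof.* Let $\mathfrak g$ be the potential kernel of $\mathbb Z^2$. Normalize it so that $\mathfrak g(0)=0$ and its combinatorial Laplacian is $\mathbf 1_0$. By [KS],
$$\mathfrak g(x)=\tfrac1{2\pi}\log|x|+c_0+c_1\operatorname{Re}(x^4)|x|^{-6}+O(|x|^{-4}).\tag{3.1}$$
We also use the difference estimate [LL, Chapter 6]: a discrete harmonic function with oscillation $M$ on a ball of radius $R$ has first differences $O(M/R)$ at the centre.

The function $h(z,w)=G(z,w)+\mathfrak g(z-w)$ is harmonic in each variable on $\Lambda$. Let $\bar z$ be the mirror image of $z$ in the nearest side of the box. The minimum principle and comparison with the half-plane Green function give
$$\tfrac1{2\pi}\log\delta(z)-C\le h(z,w)\le\mathfrak g(\bar z-w)\le\tfrac1{2\pi}\log(2\delta(z)+|z-w|)+C.$$
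Hence $h(z,w)=\frac1{2\pi}\log\delta(z)+O(1)$ when $|z-w|\le6\delta(z)$. Also $G(z,w)\le C$ when $|z-w|\ge\delta(z)/6$.

Let $r=|z-w|$ and $\delta=\delta(z)$. Since $|Y|\le1$, we may assume in the difference bounds below that $\max(r,\delta)$ is large.

Suppose $r\le\delta/2$. Then $h$ has bounded oscillation when both variables lie in the ball $B(z,3\delta/4)$. So its first differences at $(z,w)$ are $O(\delta^{-1})$, and its mixed second differences are $O(\delta^{-2})$. With (3.1), this proves ii), and i) in this range.

Suppose $r>\delta/2$. Extend $G$ to $\mathbb Z^2\times\mathbb Z^2$ by odd reflection in the sides. Folding the plane onto the box is $1$-Lipschitz. So on $B(z,r/4)\times B(w,r/4)$ the extension is bounded and harmonic in each variable. Its first differences at $(z,w)$ are therefore $O(r^{-1})$, and its mixed second differences are $O(r^{-2})$. This completes i).

For iii), the bounds on $h$ and $G$ give the estimates for $G(z,z)$ and $\|W_z\|_\infty$. Write $r=r_z(e)$. Where $r\le\delta/2$, the increments of $W_z$ are $O(\delta^{-1}+r^{-2})$. Where $\delta/2<r\le4\delta$, they are $O(\delta^{-1})$. Where $r>4\delta$, summing i) along the segment from $z$ to the nearest side shows that they are $O(\delta r^{-2})$. The squares of these bounds have bounded sum. ∎

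**Lemma 3.3.** *For every $F$ we have $\mathcal Q(F)\le C\ell\,\mathcal D(F)$.*

*Proof.* Fix a displacement $x$. Join $e$ to $e+x$ by an L-shaped path of midpoints with $O(1+|x|)$ steps. Each step is used by $O(1+|x|)$ such paths. By Cauchy–Schwarz,
$$\sum_e(F(e)-F(e+x))^2\le C(1+|x|)^2\mathcal D(F).$$
Insert this and Lemma 3.2 i) into (2.1), and sum over $|x|\le2L$. ∎

### 3.2 Decomposition into scales

**Definition 3.4.** Fix an integer $K\ge5$. Put $n=\ell/K$ and $R_k=\mathrm e^{kn}=L^{k/K}$. For $1\le k\le K$ let
$$F_{z,k}=F_z^{[(k-1)n,\,kn]},\qquad X_k(z)=X(F_{z,k}),\qquad v_k=\frac{\sqrt{2k-1}}{4\pi},\qquad Z_k(z)=\frac{X_k(z)}{v_kn^{3/2}} .$$
Let $\kappa(z)$ be the largest $k\ge1$ with $4R_k\le\delta(z)$, and let $\kappa(z)=0$ if there is none.

**Lemma 3.5.** *For fixed $K$, as $L\to\infty$:*

*i) $\mathcal Q(F_{z,k})=v_k^2n^2+o(\ell^2)$ if $k\le\kappa(z)$.*

*ii) $\mathcal Q(F_{z,k},F_{y,k'})=o(\ell^2)$ if $y=z$ and $k\ne k'$, or if $R_{k'}\le r_z(y)$.*

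*iii) If $|y-z|\le2R_{k-1}$, then $F=F_{y,k}-F_{z,k}$ satisfies $\|F\|_\infty+\mathcal D(F)\le C$.*

*Proof.* Let $F=F_{z,k}$, $r=r_z(e)$ and $r'=r_z(e')$. Then $|F(e)-F(e')|\le|\log(r/r')|$. Call $(e,e')$ *$z$-close* if $|e-e'|\le r/\ell$.

We first discard the pairs which are not close. By Lemma 3.2 i), pairs with $r'>2r$ or $r>2r'$ contribute to $\mathcal Q(F)$ at most
$$C\sum_e\sum_{e':\,r'>2r}(r')^{-4}\log^2(r'/r)\le C\sum_er^{-2}\le C\ell.$$
The other pairs which are not close contribute at most
$$C\sum_er^{-2}\sum_{r/\ell<|x|\le3r}(1+|x|)^{-2}\le C\ell\log\ell .$$
For a close pair,
$$|F(e)-F(e')|\le C\,\frac{|e-e'|}{r}\,\mathbf 1\{e\in A_{z,k}\},\qquad A_{z,k}=\{R_{k-1}/2\le r_z\le2R_k\}.\tag{3.2}$$

For ii), note that both variances are $O(\ell^2)$ by Lemma 3.3. By Cauchy–Schwarz we may therefore restrict (2.1) to pairs which are both $z$-close and $y$-close, with error $o(\ell^2)$. By (3.2), these contribute at most
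$$C\ell\sum_{e\in A_{z,k}\cap A_{y,k'}}\frac1{r_z(e)\,r_y(e)}.$$
In the first case of ii), the intersection is empty or lies in an annulus with bounded ratio of radii, so the sum is bounded. In the second case, let $D=r_z(y)$. On $A_{y,k'}$ both $r_y$ and $r_z$ are at most $3D$, and one of them is at least $D/2$. So the sum is again bounded.

For i), (3.2) shows that each dyadic range of $r$ contributes $O(\ell)$. We may thus restrict to $\max(2R_{k-1},\ell^2)\le r\le R_k/2$. There $\delta(e)\ge3r$. For close pairs with $x=e'-e$,
$$F(e')-F(e)=\xi\cdot x+O(|x|^2r^{-2}),$$
where $\xi$ depends only on $e$ and $|\xi|=1/(2\pi r)$. For each $i$ we have $\sum_j(\partial_i\partial_j\log|x|)^2=|x|^{-4}$. So Lemma 3.2 ii) gives
$$\sum_{e'\text{ close}}Y(e,e')^2(F(e)-F(e'))^2=\frac1{4\pi^2}\int_{1\le|x|\le r/\ell}\frac{(\xi\cdot x)^2}{|x|^4}\,dx+O(r^{-2})=\frac{\log r+O(\log\ell)}{16\pi^3r^2}.$$
There are two edges per unit area, and (2.1) has a factor $\frac12$. Hence
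$$\mathcal Q(F)=\int_{R_{k-1}}^{R_k}\frac{\log r}{16\pi^3r^2}\,2\pi r\,dr+o(\ell^2)=\frac{(2k-1)n^2}{16\pi^2}+o(\ell^2).$$

For iii), we have $\|F\|_\infty\le\log3$. The increments of $F$ are $O(1/R_{k-1})$ where $r\le8R_{k-1}$. They are $O(R_{k-1}r^{-2})$ where $8R_{k-1}<r<R_k/2$, and $O(1/R_k)$ where $R_k/2\le r\le2R_k$. They vanish elsewhere. The squares have bounded sum. ∎

## 4 Exponential Moment Control

### 4.1 From $L^2$ norms to exponential moments

The next lemma bounds all cumulants of $X(F)$ by one $L^2$ norm. Commutator bounds of this kind appear in [BD], and the passage from a zero-free disc to cumulants is as in [MS]. Our test functions are unbounded as $L\to\infty$, so we avoid any hypothesis on $\|F\|_\infty$.

**Lemma 4.1.** *Define*
$$D_s(e,e')=\big(\mathrm e^{s(F(e)-F(e'))}-1\big)Y(e,e').$$
*Suppose that for all complex $|s|\le1$ the operator norm of $D_s$ is at most $\frac12$, and $\sum_{e,e'}|D_s(e,e')|^2\le M$. Then for real $|s|\le\frac12$,*
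$$\log\mathbb E\,\mathrm e^{sX(F)}\le M,\qquad\Big|\log\mathbb E\,\mathrm e^{sX(F)}-\tfrac12s^2\mathcal Q(F)\Big|\le4M|s|^3 .$$

*Proof.* Let $\varphi(s)=\mathbb E\,\mathrm e^{sX(F)}$, and regard $F$ as a diagonal matrix. Since $T$ is determinantal, $\mathbb E\exp(s\sum_{e\in T}F(e))$ is the determinant of $Y\mathrm e^{sF}Y$ on the range of $Y$.

The matrix $Y_s=\mathrm e^{sF}Y\mathrm e^{-sF}=Y+D_s$ is idempotent. Therefore $YY_sY=Y-YD_s^2Y$. Multiplying the determinants for $s$ and $-s$, in which the centring cancels, gives
$$\varphi(s)\varphi(-s)=\det(I-YD_s^2Y).$$
For $|s|\le1$ the right side is non-zero, because $\|D_s\|\le\frac12$. Its modulus is at most $\mathrm e^M$, because $D_s^2$ has trace norm at most $M$.

For real $s$, Jensen's inequality gives $\varphi(-s)\ge1$, so $\varphi(s)\le\mathrm e^M$. For complex $s$ we then have $|\varphi(s)|\le\varphi(\operatorname{Re}s)\le\mathrm e^M$.

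Thus $\log\varphi$ is analytic in the unit disc, vanishes at $0$, and has real part at most $M$. By Carathéodory's inequality its Taylor coefficients have modulus at most $2M$. The linear coefficient is $0$ and the quadratic one is $\mathcal Q(F)/2$. ∎

**Lemma 4.2.**

*i) If $\|F\|_\infty+\mathcal D(F)\le A$, then $\mathbb P(|X(F)|>C_A\ell)\le L^{-5}$.*

*ii) Let $F=\Phi_1(\log r_y)+\Phi_2(\log r_z)$, where $y,z\in\Lambda$ and $\Phi_1,\Phi_2$ are $1$-Lipschitz. Then for real $|s|\le c$,*
$$\Big|\log\mathbb E\,\mathrm e^{sX(F)}-\tfrac12s^2\mathcal Q(F)\Big|\le C\ell^2|s|^3 .$$

*Proof.* For i), apply Lemma 4.1 to $F/(10A)$. The operator norm of $D_s$ is at most $\mathrm e^{1/5}-1<\frac12$. By (2.1) and Lemma 3.3 we may take $M=C_A\ell$. Markov's inequality with $s=\pm\frac12$ gives the claim.

For ii), apply Lemma 4.1 to $bF$, with $b\le\frac14$ to be chosen. Put $\omega_z=|\log(r_z(e)/r_z(e'))|$. For $|s|\le1$, convexity gives
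$$\big|\mathrm e^{sb(F(e)-F(e'))}-1\big|\le\mathrm e^{b(\omega_y+\omega_z)}-1\le2b\big(\mathrm e^{\omega_y/2}-1\big)+2b\big(\mathrm e^{\omega_z/2}-1\big).$$
Hence $|D_s|\le Cb(k_y+k_z)$ entrywise, where
$$k_z(e,e')=\big(\mathrm e^{\omega_z/2}-1\big)(1+|e-e'|)^{-2}.$$
Write $r=r_z(e)$ and $r'=r_z(e')$. Then
$$k_z(e,e')\le C\begin{cases} r^{-1}(1+|e-e'|)^{-1}&\text{if } r/2\le r'\le2r,\\ \max(r,r')^{-3/2}\min(r,r')^{-1/2}&\text{otherwise.}\end{cases}$$
In the first case $|e-e'|\le3r$. Summing over $e'$ gives
$$\sum_{e'}\frac{k_z(e,e')}{r'}\le\frac Cr,\qquad\sum_{e'}k_z(e,e')^2\le\frac{C\log(2r)}{r^2}.$$
The kernel $k_z$ is symmetric, so Schur's test and the first bound show that its operator norm is at most $C$. The second bound gives $\sum_{e,e'}k_z^2\le C\ell^2$. The same holds for $k_y$. For a small absolute $b$, Lemma 4.1 therefore applies with $M=C\ell^2$. ∎

### 4.2 Gaussian estimates – proof of Proposition 2.4

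**Corollary 4.3.** *Fix $K$ and real numbers $\theta_k,\theta_k'$. Suppose $J\le\kappa(z)$, $0\le j\le\kappa(y)$ and $R_j\le r_z(y)$. Then*
$$\log\mathbb E\exp\Big(n\sum_{k\le J}\theta_kZ_k(z)+n\sum_{k\le j}\theta_k'Z_k(y)\Big)=\frac n2\Big(\sum_{k\le J}\theta_k^2+\sum_{k\le j}\theta_k'^2\Big)+o(\ell).$$

*Proof.* We have $nZ_k=X_k/(v_k\sqrt n)$. So Lemma 4.2 ii) applies with $s$ of order $\ell^{-1/2}$, and its error is of order $\sqrt\ell$. Lemma 3.5 i) and ii) give the variance. ∎

*Proof.* (Of Proposition 2.4) Fix $K$. For large $L$ we have $\kappa(z)=K-1$. Let $F=\sum_{k<K}F_{z,k}$. By Lemma 3.5,
$$\mathcal Q(F)=(1-1/K)^2\frac{\ell^2}{16\pi^2}+o(\ell^2).$$
Lemma 4.2 ii) with $s=\theta/\ell$ shows that $4\pi X(F)/\ell$ converges to a centred Gaussian with variance $(1-1/K)^2$.

The remainder is $\bar G_z-F=W_z+F_z^{[(K-1)n,\log\delta(z)]}$. By Lemmas 3.2 and 3.3, $\Psi(z)-X(F)$ has variance at most $C\ell^2/K$ for large $L$. Now let $K\to\infty$. ∎

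## 5 Extremes From Exponential Moments

We first collect the error terms.

**Lemma 5.1.** *Fix $K$. Whp the following hold for all $y,z\in\Lambda$ and all $j,k$, with an absolute constant $C$.*

*i) $|X_k(z)|\le CK^{-1/2}\ell^{3/2}$.*

*ii) $\big|\Psi(z)-\sum_{k\le j}X_k(z)\big|\le CK^{-1/2}\ell^{3/2}$ whenever $0\le\log\delta(z)-jn\le5n$. This includes $j=\kappa(z)$.*

*iii) $|X_k(y)-X_k(z)|\le C\ell$ whenever $|y-z|\le2R_{k-1}$.*

*Proof.* Let $F=F_z^{[s,t]}$ with $t-s\le5n$. For large $L$, Lemma 3.3 gives $\mathcal Q(F)\le C\ell^2/K$. Lemma 4.2 ii) then gives
$$\log\mathbb E\exp\big(\pm\sqrt{K/\ell}\,X(F)\big)\le C\ell .$$
So, after increasing $C$, we have $\mathbb P(|X(F)|>CK^{-1/2}\ell^{3/2})\le L^{-5}$. A union bound proves i).

The difference in ii) equals $X(F_z^{[jn,\log\delta(z)]})+X(W_z)$. The first term is covered by the bound just proved. The second is covered by Lemmas 3.2 iii) and 4.2 i).

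Finally, iii) follows from Lemmas 3.5 iii) and 4.2 i), with a union bound over at most $KL^4$ triples. ∎

### 5.1 Upper bounds – proof of Proposition 2.5

*Proof.* (Of Proposition 2.5) Fix $K$, and put $S_{ij}(z)=\sum_{k=i}^jZ_k(z)$. We claim that whp
$$|S_{ij}(z)|\le2(K-i+1)+1\qquad\text{for all }z\text{ and all }1\le i\le j\le\kappa(z).\tag{5.1}$$

Fix $i\le j$, and cut $\Lambda$ into squares of side $\lceil R_{i-1}\rceil$. In each square containing a point with $\kappa\ge j$, choose one such point. At most $C\mathrm e^{2n(K-i+1)}$ points are chosen. At a chosen point $z$, Corollary 4.3 gives
$$\log\mathbb E\,\mathrm e^{\pm2nS_{ij}(z)}\le2n(K-i+1)+o(\ell).$$
By Markov's inequality,
$$\mathbb P\big(|S_{ij}(z)|>2(K-i+1)+\tfrac12\big)\le\exp\big(-2n(K-i+1)-n+o(\ell)\big).$$
A union bound handles the chosen points. By Lemma 5.1 iii), $S_{ij}$ varies by $o(1)$ within each square. This proves (5.1).

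Put $v_0=0$. Summation by parts gives
$$\sum_{k\le j}X_k(z)=n^{3/2}\sum_{i\le j}(v_i-v_{i-1})S_{ij}(z).$$
The coefficients are positive. So on the event (5.1), for all $j\le\kappa(z)$,
$$\Big|\sum_{k\le j}X_k(z)\Big|\le\Gamma_j\,\ell^{3/2},\qquad\Gamma_j=K^{-3/2}\sum_{i\le j}(v_i-v_{i-1})\big(2(K-i+1)+1\big).\tag{5.2}$$
The numbers $\Gamma_j$ increase with $j$. If $K\to\infty$ and $j/K\to\beta\in(0,1]$, then
$$\Gamma_j\to\int_0^\beta2(1-\alpha)\,d\Big(\frac{\sqrt{2\alpha}}{4\pi}\Big)=\gamma_\beta .$$
By Lemma 5.1 ii), whp $\max_z|\Psi(z)|\le(\Gamma_K+CK^{-1/2})\ell^{3/2}$. Taking $K$ large gives the first bound.

For the second bound, let $j=\lceil\beta K\rceil$ and $|y-z|\le L^\beta\le R_j$. We may assume $\kappa(z)\ge\kappa(y)$. Expand $\Psi(y)$ and $\Psi(z)$ by Lemma 5.1 ii), using $\kappa(y)$ and $\kappa(z)$ terms respectively. By (5.2), the terms with $k\le j$ contribute at most $2\Gamma_j\ell^{3/2}$ to the difference.

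Terms with $k>j$ occur only if $\kappa(z)>j$. In that case $\delta(y)\ge\delta(z)/2$, so $\kappa(y)\ge\kappa(z)-1$. By Lemma 5.1 iii), these terms cancel up to $O(K\ell)$, except for at most one, which is bounded by Lemma 5.1 i). Hence whp
$$|\Psi(y)-\Psi(z)|\le(2\Gamma_j+CK^{-1/2})\ell^{3/2}$$
for all such pairs. Take $K$ large. ∎

### 5.2 Lower bound – proof of Proposition 2.6

Fix $K$, and put $J=K-4$ and $\zeta=1/(10K)$. Call $z$ *good* if $Z_k(z)\ge2-\zeta$ for all $k\le J$. We first show that a square of side $R_J$ contains a good point with probability that is not too small. We then use many distant squares.

**Lemma 5.2.** *Let $B\subset\{\delta\ge L/4\}$ be a lattice square of side $\lfloor R_J\rfloor$. For large $L$, the probability that $B$ contains a good point is at least $\mathrm e^{-3n}$.*

*Proof.* For large $L$, every $z\in B$ has $\kappa(z)\ge J$. Let $N$ be the number of good points in $B$.

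For the first moment, fix $z\in B$. Let $\tilde{\mathbb P}$ have density proportional to $\exp(2n\sum_{k\le J}Z_k(z))$. Corollary 4.3, with one $\theta_k$ equal to $2\pm\zeta$ and the others equal to $2$, gives
$$\tilde{\mathbb P}(|Z_k(z)-2|>\zeta)\le2\exp(-n\zeta^2/2+o(\ell)).$$
So with $\tilde{\mathbb P}$-probability at least $\frac12$, all the $Z_k(z)$ are within $\zeta$ of $2$. The normalizing constant of $\tilde{\mathbb P}$ is $\exp(2nJ+o(\ell))$. Undoing the tilt,
$$\mathbb P(z\text{ is good})\ge\exp\big(-2nJ(1+\zeta)-o(\ell)\big),\qquad \mathbb EN\ge\exp\big(-2nJ\zeta-o(\ell)\big).$$

For the second moment, let $y,z\in B$, and let $j\in\{0,\dots,J\}$ be the largest index with $R_j\le r_z(y)$. Keep all $J$ conditions at $z$, and only the first $j$ at $y$. Markov's inequality and Corollary 4.3, with all parameters equal to $2$, give
$$\mathbb P(y\text{ and }z\text{ are good})\le\exp\big(-2n(J+j)(1-\zeta)+o(\ell)\big).$$
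At most $C\mathrm e^{2n(J+j+1)}$ pairs have a given $j$. Therefore
$$\mathbb EN^2\le\exp(2n+4nJ\zeta+o(\ell)).$$
Since $8J\zeta<\frac45$, we conclude that
$$\mathbb P(N>0)\ge\frac{(\mathbb EN)^2}{\mathbb EN^2}\ge\exp(-2n-8nJ\zeta-o(\ell))\ge\mathrm e^{-3n}.\qquad∎$$

**Lemma 5.3.** *Let $f,g$ take values in $[0,1]$ and depend on the restrictions of $T$ to disjoint edge sets $S,S'$. Then*
$$\operatorname{Cov}(f,g)\le\sum_{e\in S,\,e'\in S'}Y(e,e')^2.$$

*Proof.* We use an argument of Newman [Ne]. Let $N_S=|T\cap S|$. The functions $N_S\pm f$ and $N_{S'}\pm g$ are increasing. By negative association,
$$\operatorname{Cov}(N_S+f,N_{S'}+g)\le0,\qquad \operatorname{Cov}(N_S-f,N_{S'}-g)\le0 .$$
Adding these gives $\operatorname{Cov}(f,g)\le-\operatorname{Cov}(N_S,N_{S'})$, which equals the stated sum. ∎

*Proof.* (Of Proposition 2.6) Place at least $c\,\mathrm e^{4n}$ squares as in Lemma 5.2 at mutual distances at least $R_{J+2}$. This is possible because $L/R_{J+2}=\mathrm e^{2n}$.

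The event that a square contains a good point depends only on the $O(R_J^2)$ edges within distance $R_J$ of the square. By Lemmas 5.3 and 3.2 i), the covariance of two such events is at most
$$CR_J^4R_{J+2}^{-4}=C\mathrm e^{-8n}.$$
Each event has probability at least $\mathrm e^{-3n}$. Chebyshev's inequality, applied to the number of squares containing a good point, gives
$$\mathbb P(\text{no square contains a good point})\le C\mathrm e^{-n}+C\mathrm e^{-2n}\to0 .$$

For a good point $z$ with $\delta(z)\ge L/4$, Lemma 5.1 ii) applies with $j=J$. Hence whp
$$\max_z\Psi(z)\ge\Big((2-\zeta)K^{-3/2}\sum_{k\le K-4}v_k-CK^{-1/2}\Big)\ell^{3/2}.$$
As $K\to\infty$, the coefficient tends to
$$2\int_0^1\frac{\sqrt{2\alpha}}{4\pi}\,d\alpha=\frac{\sqrt2}{3\pi}=\gamma .$$
Corollary 4.3 holds for parameters of either sign, so the same argument applies to $-\Psi$. ∎
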